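\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\MV}{\operatorname{MV}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\bff}{{\boldsymbol{f}}}
\newcommand{\bfg}{{\boldsymbol{g}}}
\newcommand{\bfF}{{\boldsymbol{F}}}
\newcommand{\bfG}{{\boldsymbol{G}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
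\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[An arithmetic \L ojasiewicz inequality]{An arithmetic \L ojasiewicz inequality and the computation of singular zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a common zero of $n$ integer forms in $n+1$ variables with finitely many projective zeros can be approximated in randomized time polynomial in the size of the forms, the number of digits, and the \L ojasiewicz exponent of the zeros. The bound holds for every such input. It involves no condition number, and allows exponentially many zeros of exponential multiplicity.

The key is a \L ojasiewicz inequality for most paths of a homotopy between sparse integer systems, in which the logarithm of the constant is polynomial instead of exponential in the number of variables. We obtain it by combining the Poisson formula for the sparse resultant with potential theory on the curve of solutions.
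\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Resultants and homotopies are two of the main tools for solving systems of polynomial equations, see for instance \cite{Can90,HS95,SW05}. Resultants, like other symbolic methods, come with guarantees for degenerate inputs. They treat all the zeros at once, and so their cost is in general exponential in the number of variables \cite{Ren89,GLS01}. A homotopy can follow a single zero, and Smale's 17th problem asks whether one zero can be found in polynomial time on average \cite{Sma98}. The answer is affirmative \cite{BP11,BC11,Lai17}.

These solutions measure the cost of a path by its condition number \cite{SS93}, which is infinite at a multiple zero. In practice such zeros are reached by an \emph{endgame}: the path is followed until it obeys its Puiseux expansion, and its limit is then extrapolated \cite{MSW91,HV98}. For integer systems, this regime may begin only at a doubly exponentially small distance from the target.

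In this paper we prove that, for arithmetic reasons, this behavior is confined to a small fraction of the paths. We deduce an algorithm that approximates true zeros of singular systems, and not merely points where the equations are small.

Let $\bff=(f_1,\dots,f_n)$ be a family in $\Z[x_1,\dots,x_n]$, given by the list of its terms together with positive integers $d_i\ge\deg(f_i)$. Its \emph{size} $L\ge2$ is the sum of $n$, the $d_i$'s, and the bit lengths of all its coefficients. Set $D=d_1\cdots d_n$, and let $V(\bff)\subset\C^n$ be the set of zeros. We use the sup-norm on $\C^n$. An isolated zero $a$ has a multiplicity $m_a$ and a \emph{\L ojasiewicz exponent} $\ell_a$. The latter is the infimum of the $\ell$ such that $\|\bff(x)\|\ge c\|x-a\|^{\ell}$ near $a$ for some $c>0$, and it satisfies $\ell_a\le m_a$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $\bff$, integers $\ell,k\ge1$ and $0<\delta<1$, performs $(L\ell k/\delta)^{O(1)}$ bit operations and either fails or returns a point of $\Q(\ii)^n$, with the following guarantees.
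\begin{enumerate}
\item The probability that it returns a point which is not within $2^{-k}$ of $V(\bff)$ is at most $\delta$.
\item For every set $Z$ of isolated zeros with \L ojasiewicz exponent at most $\ell$, it returns a point within $2^{-k}$ of $Z$ with probability at least
\[
\frac1D\sum_{a\in Z}m_a-\delta .
\]
\end{enumerate}
\end{theorem}

Nothing is assumed about $\bff$. It may have zeros at infinity, components of positive dimension, and other zeros with larger exponents.

\begin{example}
Suppose that the lowest-order forms of the $f_i$'s at $a$ have degrees $\nu_i$ and no nontrivial common zero. Then $m_a=\nu_1\cdots\nu_n$, whereas $\ell_a=\max_i\nu_i\le L$. Hence Theorem \ref{thm:main} reaches zeros of multiplicity $2^n$ or more in polynomial time.
\end{example}

In Smale's projective setting we obtain the following worst-case result. The exponent of a projective zero is computed in any affine chart containing it.

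\begin{corollary}\label{cor:smale}
There is a randomized algorithm that, given $k\ge1$ and $n$ integer forms in $n+1$ variables of size $L$ with finitely many zeros in $\PP^n(\C)$, does the following with probability at least $3/4$. It stops after $(L\ell k)^{O(1)}$ bit operations, where $\ell$ is the largest \L ojasiewicz exponent of these zeros, and returns a point within $2^{-k}$ of one of them in a standard affine chart. The number $\ell$ is not part of the input.
\end{corollary}

The method also allows exact tests at the zero that it finds. This leads to a statement in which no exponent appears.

\begin{theorem}\label{thm:count}
There is a randomized algorithm that, given any $\bff$ as above and $0<\varepsilon<1$, performs $L^{O(1/\varepsilon)}$ bit operations and, with probability at least $3/4$, returns the number of distinct isolated zeros of $\bff$ in $\C^n$ up to an error of at most $\varepsilon D$.
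\end{theorem}

These results rest on an inequality that holds for arbitrary supports with positive mixed volume. To state it, let $\cA_1,\dots,\cA_n\subset\N^n$ be finite sets of exponents of total degree at most $d$, with convex hulls $\Delta_i$, and let $\Delta_0$ be the standard simplex. From now on we set
\[
D=\MV(\Delta_1,\dots,\Delta_n)>0,\qquad
\kappa=\frac1D\sum_{i=1}^n\MV(\Delta_0,\dots,\Delta_{i-1},\Delta_{i+1},\dots,\Delta_n).
\]
By monotonicity of the mixed volume, $\kappa\le n$ when every $\Delta_i$ contains a translate of $\Delta_0$. Let $f_i,g_i\in\Z[x_1,\dots,x_n]$ have support contained in $\cA_i$. We suppose that $\bfg$ is a \emph{start system}: none of its directional resultants, in the sense of \cite{DS15}, vanishes, and its $D$ roots in $(\C^\times)^n$ are simple. Choose $h\ge1$ such that
\[
2nd\le\e^h,\qquad \#\cA_i\le\e^h,\qquad \|f_i\|_1+\|g_i\|_1\le\e^h\qquad\text{for all }i,
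\]
where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients.

The roots of $\bff+t\bfg$ in the torus, for general $t$, are parametrized by a compact Riemann surface $X$, with a map $t\colon X\to\PP^1$ of degree $D$ and meromorphic coordinates $\xi=(\xi_1,\dots,\xi_n)$. Write $e_b$ for the ramification index of $t$ at $b\in X$. A point $p$ with $t(p)=0$ is \emph{$\ell$-fast} if $\xi$ is finite at $p$ and
\[
\xi-\xi(p)=O(|t|^{1/\ell})\quad\text{near }p .
\]
Then $\xi(p)$ is a zero of $\bff$, isolated or not. For $0<r<1$, we consider two random points of $X$. The point $p$ lies over $t=0$ and is chosen with probability $e_p/D$. The point $z$ is \emph{uniform over $|t|=r$}: it is a uniformly chosen point of the fiber over a uniformly chosen point of this circle.

\begin{theorem}\label{thm:loj}
For every $0<r<1$ there is a joint distribution of $p$ and $z$ such that, for every integer $\ell\ge1$ and every $0<\delta<1$,
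\[
\Prob\big(p\text{ is $\ell$-fast and }\|\xi(z)-\xi(p)\|>K\,r^{1/\ell}\big)\le\delta,
\]
where $K=\ell\exp\big(40\,n^2d\,(1+\kappa)\,h/\delta\big)$.
\end{theorem}

The constant does not depend on $D$, on the multiplicities of the zeros, or on the winding numbers $e_p$. Moreover, the disc $|t|\le r$ is allowed to contain branch points.

For the proof, we use the Poisson formula and the height bound of D'Andrea and Sombra \cite{DS15} to produce, for each function on $X$ of small degree and height, an integer equation whose height per root is small. Such an equation controls the poles of the function inside the unit disc, because its value at $t=0$ is a nonzero integer polynomial. We apply this to the velocity of the paths, and pass from velocities to distances by the maximum principle.

In \S\ref{sec:prelim} we collect the facts we need on resultants, on the surface $X$ and on harmonic measure. The integer equations are constructed in \S\ref{sec:basic}, and Theorem \ref{thm:loj} is proved in \S\ref{sec:loj}. The algorithms, including a version for sparse systems (Theorem \ref{thm:sparse}), are in \S\ref{sec:algo}. In \S\ref{sec:comp} we discuss earlier work and the limits of our results.

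\section{Preliminaries}\label{sec:prelim}

We keep the notation of Theorem \ref{thm:loj}. We set $\bfF=\bff+t\bfg$, write $J=\partial\bfF/\partial x$ for its Jacobian matrix, and put
\[
H=4(1+\kappa)h,\qquad A=2ndH .
\]
The \emph{dense case} is the one where $\cA_i=d_i\Delta_0\cap\N^n$ and $g_i=x_i^{d_i}-1$. Then $D=d_1\cdots d_n$ and $\kappa\le n$, and we can take $h=L^{O(1)}$. This $\bfg$ is a start system, because its roots are simple and its homogenization has no zero on the coordinate hyperplanes of $\PP^n$.

\subsection{Sparse resultants}\label{sec:res}
Let $s\ge1$ be an integer and $\cA_0=s\Delta_0\cap\N^n$. The sparse resultant $\Res$ of $\cA_0,\dots,\cA_n$ is an integer polynomial in the coefficients of $n+1$ polynomials $G_0,\dots,G_n$ with these supports. We use three results from \cite{DS15}.
\begin{enumerate}
\item[(R1)] It is homogeneous in the coefficients of each $G_i$, and its degree $D_i$ is the mixed volume of the convex hulls of the other supports (Proposition 3.4). Thus $D_0=D$ and $D_1+\dots+D_n=s\kappa D$.
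\item[(R2)] Its coefficients have absolute value at most $\prod_{i=0}^n(\#\cA_i)^{D_i}$ (Proposition 3.15).
\item[(R3)] If no directional resultant of $G_1,\dots,G_n$ vanishes, then this family has $D$ roots $a$ in $(\C^\times)^n$, counted with multiplicity, and
\[
\Res(G_0,\dots,G_n)=c\prod_aG_0(a)^{m_a}
\]
with $c\ne0$ independent of $G_0$ (Theorem 1.1).
\end{enumerate}

\subsection{The curve of solutions}\label{sec:curve}
Since $t^{-1}\bfF$ tends to $\bfg$ as $t\to\infty$, for all but finitely many $t$ the system $\bfF$ has no vanishing directional resultant and has $D$ simple roots in the torus. These roots form an unramified covering of a cofinite subset of $\PP^1$, and $X$ is its smooth compactification. It may be disconnected, and each of its components maps onto $\PP^1$. The fiber over $\infty$ consists of $D$ points, where $\xi$ takes as values the roots of $\bfg$.

Differentiating the identity $\bfF(t,\xi)=0$, we see that the \emph{velocity} $w=t\,{\rm d}\xi/{\rm d}t$ is given by
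\begin{equation}\label{eq:w}
w=-t\,J^{-1}\bfg(\xi).
\end{equation}

\begin{lemma}\label{lem:fast}
Let $\ell\ge1$ be an integer.
\begin{enumerate}
\item A point $p$ over $0$ is $\ell$-fast if and only if $w_j^\ell/t$ is finite at $p$ for every $j$.
\item Let $a$ be an isolated zero of $\bff$ in $(\C^\times)^n$ or, in the dense case, in $\C^n$. The indices $e_p$ of the points $p$ over $0$ with $\xi(p)=a$ add up to $m_a$. These points are $\ell$-fast if $\ell\ge\ell_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a local coordinate $\varpi$ at $p$ with $t=\varpi^{e_p}$. If $\xi_j=\sum_kc_k\varpi^k$, then $w_j=\sum_k(k/e_p)c_k\varpi^k$. Both conditions in (1) say that, for each $j$, we have $c_k=0$ for all nonzero $k<e_p/\ell$.

For small $t$, the system $\bfF$ has $m_a$ zeros close to $a$, counted with multiplicity, and they are isolated. For general $t$ they are among the $D$ simple roots in the torus. In the dense case, this is because these roots exhaust the B\'ezout bound. This gives the first claim in (2). The second follows from $\bff(\xi)=-t\bfg(\xi)=O(|t|)$ and the definition of $\ell_a$.
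\end{proof}

The next lemma is an instance of the classical relation between Jacobians and traces \cite{SS75}.

\begin{lemma}\label{lem:ram}
Let $b\in X$ with $t(b)\ne\infty$, and let $\pi_b\ge0$ be the largest order of a pole of the $\xi_j$'s at $b$. Then
\[
e_b-1\le\ord_b(\det J)+2nd\,\pi_b .
\]
\end{lemma}

\begin{proof}
Take a local coordinate with $t-t(b)=\varpi^{e_b}$. As $\omega$ runs over the $e_b$-th roots of unity, the Laurent series $\xi(\omega\varpi)$ are distinct solutions of $\bfF=0$. Write $\bfF(x)-\bfF(y)=M(x,y)(x-y)$ for a polynomial matrix $M$ of degree less than $d$ in $(x,y)$ with $M(x,x)=J$, and expand
\[
\det M=\sum_{|\alpha|+|\beta|\le nd}c_{\alpha\beta}(t)\,x^\alpha y^\beta .
\]
At $(\xi(\varpi),\xi(\omega\varpi))$ this determinant equals $\det J$ if $\omega=1$, and vanishes otherwise. Hence, for $m=1-e_b+nd\,\pi_b$,
\[
\varpi^m\det J=\sum_{\alpha,\beta}c_{\alpha\beta}(t)\,\xi(\varpi)^\alpha\sum_\omega(\omega\varpi)^m\xi(\omega\varpi)^\beta .
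\]
The series $\varpi^m\xi^\beta$ has order greater than $-e_b$, and summing over $\omega$ retains only the exponents divisible by $e_b$. So the inner sums are holomorphic, which implies that $m+\ord_b(\det J)\ge-nd\,\pi_b$.
\end{proof}

\subsection{Harmonic measure}\label{sec:harm}
We refer to \cite{AS60} for potential theory on Riemann surfaces. The \emph{trace} of a function $\psi$ on $X$ is $\Tr\psi(t_0)=\sum_{t(b)=t_0}e_b\,\psi(b)$. The trace of a function that is harmonic over a disc is harmonic, since it is continuous and is harmonic off a finite set. We write $M_\rho$ for the mean over the circle $|t|=\rho$. Thus the expectation of $\psi$ at a point which is uniform over this circle is $M_\rho(\Tr\psi)/D$.

Set $X_r=\{b\in X\mid|t(b)|<r\}$. The Dirichlet problem is solvable on $X_r$, because $\log(|t|/r)$ is a barrier. For $p\in X_r$, let $\nu_p$ be the harmonic measure on $\partial X_r$ seen from $p$. If $U$ is harmonic on $X_r$ and continuous on its closure, then
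\[
\sum_{t(p)=0}e_p\int U\dd\nu_p=\Tr U(0)=M_r(\Tr U).
\]
Therefore, if $p$ is drawn over $0$ with probability $e_p/D$ and then $z$ is drawn from $\nu_p$, the point $z$ is uniform over $|t|=r$. \emph{This is the joint distribution of $(p,z)$ that we use throughout.}

\section{Basic estimates for functions on the curve}\label{sec:basic}

In this section we attach an integer equation to each function on $X$ of bounded degree and height, and derive its first consequences.

\begin{definition}
Let $s\ge1$ be an integer. A map $\varphi\colon X\to\PP^1$ has \emph{weight at most $s$} if $\varphi=P(t,\xi)/Q(t,\xi)$, where $P,Q\in\Z[t,x_1,\dots,x_n]$ have total degree at most $s$, satisfy $\|P\|_1,\|Q\|_1\le\e^{sh}$, and do not both vanish identically on any component of $X$. We denote by $X^\varphi$ the union of the components on which $\varphi$ is not identically $\infty$.
\end{definition}

The notion is symmetric in $\varphi$ and $1/\varphi$. In what follows, poles of $\varphi$ and traces of functions built from $\varphi$ are taken on $X^\varphi$.

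\begin{example}\label{ex:weights}
Each $\xi_j$ has weight at most $1$. Consider $J$, or the matrix obtained by replacing one of its columns by $\bfg$. Its entries have total degree at most $d$, and their norms add up to at most $(d+1)\e^h\le\e^{2h}$ along each row. Also, $\det J$ does not vanish identically on any component of $X$. By \eqref{eq:w} and Cramer's rule, the functions $1/\det J$, $t^n/\det J$ and $w_j$ have weight at most $2nd$, and $w_j^\ell/t$ has weight at most $2nd\,\ell$.
\end{example}

\begin{proposition}\label{prop:eq}
Let $\varphi$ have weight at most $s$. There are $R\in\Z[t,u]$ and $R_0\in\Z[t]$ such that $R(0,u)\ne0$,
\begin{equation}\label{eq:R}
R(t,u)=R_0(t)\prod_{b\in X^\varphi,\ t(b)=t}(u-\varphi(b))
\end{equation}
for general $t$, and
\[
\deg_tR\le sDH,\qquad \log\sup_{|t|,|u|\le1}|R(t,u)|\le sDH .
\]
\end{proposition}

\begin{proof}
With notation as in \S\ref{sec:res}, put $R=\Res(uQ-P,F_1,\dots,F_n)$. By (R3), for general $t$ this is a nonzero multiple of the product of the values of $uQ-P$ on the fiber. The factors coming from points outside $X^\varphi$ are nonzero and do not involve $u$. Hence \eqref{eq:R} holds, with $R_0$ the leading coefficient of $R$ in $u$. By (R1), $\deg_tR\le sD(1+\kappa)$.

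We have $\#\cA_0\le(n+1)^s\le\e^{sh}$. By (R1) and (R2), both the number of terms of $\Res$ and the absolute values of its coefficients are at most $\exp(shD(1+\kappa))$. For $|t|,|u|\le1$, the coefficients of $uQ-P$ are bounded by $2\e^{sh}\le\e^{2sh}$, and those of the $F_i$'s by $\e^h$. It follows that
\[
\log|R(t,u)|\le shD\big(2(1+\kappa)+2+\kappa\big)\le sDH .
\]
Finally we divide $R$ by the largest possible power of $t$. By the maximum principle, this preserves the bounds.
\end{proof}

For such an $R$, Jensen's formula in the variable $u$ gives, for general $t$,
\begin{equation}\label{eq:Phi}
\Phi(t):=\int_0^{2\pi}\log|R(t,\e^{\ii\theta})|\,\frac{{\rm d}\theta}{2\pi}=\log|R_0(t)|+\Tr\log^+|\varphi|\,(t).
\end{equation}
The function $\Phi$ is subharmonic on $\C$, and
\begin{equation}\label{eq:Phibound}
\Phi(t)\le sDH\,(1+\log^+|t|).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\varphi$, $R$ and $\Phi$ be as above.
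\begin{enumerate}
\item For $t_0\in\C$, the orders of the poles of $\varphi$ over $t_0$ add up to at most $\ord_{t_0}(R_0)$. In particular, $\varphi$ has at most $sDH$ poles over $\C$, counted with their orders.
\item For $t_0\in\{0,\infty\}$,
\[
\sum_{t(b)=t_0,\ \varphi(b)\ne\infty}e_b\log^+|\varphi(b)|\le sDH .
\]
For $t_0=0$, this sum is at most $\Phi(0)$.
\item For $\rho>0$, we have $M_\rho(\Tr\log^+|\varphi|)\le sDH\,(1+|\log\rho|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the orders in (1) add up to $m$, then $\Tr\log^+|\varphi|=-m\log|t-t_0|+O(1)$ near $t_0$. Since $\Phi$ is locally bounded above, (1) follows from \eqref{eq:Phi}.

By \eqref{eq:R} and Hurwitz's theorem, $R(0,u)$ is divisible by $\prod_b(u-\varphi(b))^{e_b}$, the product being over the points in (2) for $t_0=0$. The leading coefficient of $R(0,u)$ is a nonzero integer, so the sum in (2) is at most $\Phi(0)\le sDH$. For $t_0=\infty$ we argue in the same way with $t^{\deg_tR}R(1/t,u)$.

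The lowest nonzero coefficient of $R_0$ is also an integer, and so
\[
M_\rho(\log|R_0|)\ge-\deg(R_0)\log^+(1/\rho).
\]
Together with \eqref{eq:Phi} and \eqref{eq:Phibound}, this gives (3).
\end{proof}

We say that $b\in X$ is \emph{critical} if $t(b)\in\C^\times$ and either $\xi$ has a pole at $b$ or $\det J$ vanishes at $b$. By Lemma \ref{lem:ram}, the map $t$ is unramified at all other points over $\C^\times$.

\begin{corollary}\label{cor:crit}
The indices $e_b$ of the critical points add up to at most $4nAD$.
\end{corollary}

\begin{proof}
At a critical point, Lemma \ref{lem:ram} gives $e_b\le2\max(0,\ord_b(\det J))+3nd\,\pi_b$. By Lemma \ref{lem:basic}(1), applied to $1/\det J$ and to the $\xi_j$'s, the sum is at most $2AD+3n^2dHD\le4nAD$.
\end{proof}

\section{The \L ojasiewicz inequality}\label{sec:loj}

Lemma \ref{lem:basic}(2) bounds the finite values of a function on the fiber over $0$. The next result shows that the same bound holds for a superharmonic majorant of the function. This is what allows us to leave that fiber.

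\begin{proposition}\label{prop:major}
Let $\varphi$ have weight at most $s$ and let $0<r<1$. There are $r_0>r$ and a continuous function $W\colon X_{r_0}\to[0,\infty]$, superharmonic on $X_{r_0}\cap X^\varphi$ and harmonic where it is finite, such that $\log^+|\varphi|\le W$ and
\[
\sum_{t(p)=0,\ \varphi(p)\ne\infty}e_p\,W(p)\le sDH .
\]
\end{proposition}

\begin{proof}
Choose $r_0\in(r,1)$ such that no ramification point of $t$ and no pole of $\varphi$ lies over $|t|=r_0$. Put $Y=X_{r_0}\cap X^\varphi$, and set $W=\infty$ on $X_{r_0}\setminus Y$. Let $W_0$ be the harmonic function on $Y$ with boundary values $\log^+|\varphi|$. For each pole $b\in Y$ of $\varphi$, let $n_b$ be its order and $G_b$ the Green function with pole $b$ of its component of $Y$, extended by zero to the other components. On $Y$ we define
\[
W=W_0+\sum_bn_bG_b\ge0 .
\]
The function $\log|\varphi|-W$ extends subharmonically across the poles and is nonpositive on $\partial Y$. Hence $\log^+|\varphi|\le W$.

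The trace of $W_0$ is harmonic, and the trace of $G_b$ is the Green function of the disc $|t|<r_0$ with pole $t(b)$. Thus, for $0<\rho<r_0$,
\[
M_\rho(\Tr W)=M_{r_0}(\Tr\log^+|\varphi|)+\sum_bn_b\log\frac{r_0}{\max(\rho,|t(b)|)} .
\]
By Lemma \ref{lem:basic}(1) and Jensen's formula, the last sum is at most $M_{r_0}(\log|R_0|)-M_\rho(\log|R_0|)$. Using \eqref{eq:Phi}, \eqref{eq:Phibound} and the subharmonicity of $\Phi$, we get
\[
M_\rho\big(\Tr(W-\log^+|\varphi|)\big)\le M_{r_0}(\Phi)-M_\rho(\Phi)\le sDH-\Phi(0).
\]
The function $W-\log^+|\varphi|$ is nonnegative, and it is continuous at the points where $\varphi$ is finite. Letting $\rho\to0$, we deduce that
\[
\sum_{t(p)=0,\ \varphi(p)\ne\infty}e_p\big(W(p)-\log^+|\varphi(p)|\big)\le sDH-\Phi(0).
\]
We conclude by adding the last inequality in Lemma \ref{lem:basic}(2).
\end{proof}

\begin{corollary}\label{cor:markov}
Let $\varphi$ have weight at most $s$ and let $\lambda>0$. Each of the events
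\[
\{\varphi(p)\ne\infty\text{ and }|\varphi(p)|>\e^\lambda\},\qquad\{\varphi(p)\ne\infty\text{ and }|\varphi(z)|>\e^\lambda\}
\]
has probability at most $sH/\lambda$.
\end{corollary}

\begin{proof}
Superharmonicity gives $\int W\dd\nu_p\le W(p)$. Both bounds then follow from Proposition \ref{prop:major} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loj}]
Fix an index $j$ and numbers $\lambda,\varepsilon>0$. Let $W$ be the function given by Proposition \ref{prop:major} for $\varphi=w_j^\ell/t$. By Lemma \ref{lem:fast}(1) and Example \ref{ex:weights},
\begin{equation}\label{eq:Wsum}
\sum_{p\ \ell\text{-fast}}\frac{e_p}{D}\,W(p)\le\ell A .
\end{equation}
Let $p$ be $\ell$-fast, and consider on the closure of $X_r$ the continuous functions
\[
\psi=\frac{|\xi_j-\xi_j(p)|^2}{|\xi_j-\xi_j(p)|^2+\varepsilon^2},\qquad
\Gamma=\frac{\ell^2\e^{2\lambda/\ell}}{\varepsilon^2}\big(r^{2/\ell}-|t|^{2/\ell}\big),
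\]
with $\psi=1$ at the poles of $\xi_j$. Let $U$ be the harmonic function on $X_r$ with boundary values $\psi$, so that $0\le U\le1$. We claim that
\begin{equation}\label{eq:claim}
U\le\psi+\Gamma+W/\lambda\quad\text{on }X_r .
\end{equation}

This is clear where $W\ge\lambda$, and also over $|t|=r$. Hence it holds outside the open set $\Omega=\{b\in X_r\mid W(b)<\lambda\}$ and on the boundary of this set. On $\Omega$, the function $W$ is harmonic and $|w_j|^\ell\le\e^\lambda|t|$. Off a finite subset of $\Omega$, the function $\xi_j$ is holomorphic and $\zeta=\log t$ is a local coordinate, with ${\rm d}\xi_j/{\rm d}\zeta=w_j$. The Laplacian of $y\mapsto|y|^2/(|y|^2+\varepsilon^2)$ on $\C$ is
\[
\frac{4\varepsilon^2(\varepsilon^2-|y|^2)}{(|y|^2+\varepsilon^2)^3}\le\frac4{\varepsilon^2}.
\]
Therefore the Laplacians with respect to $\zeta$ satisfy
\[
\nabla^2\psi\le\frac{4|w_j|^2}{\varepsilon^2}\le\frac{4\,\e^{2\lambda/\ell}|t|^{2/\ell}}{\varepsilon^2}=-\nabla^2\Gamma .
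\]
So $U-\psi-\Gamma-W/\lambda$ is subharmonic on $\Omega$ off a finite set. Being continuous, it is subharmonic on all of $\Omega$. No component of $X$ is contained in $\Omega$, and so the maximum principle proves \eqref{eq:claim}.

We have $\psi(p)=0$, and $\psi>1/2$ wherever $|\xi_j-\xi_j(p)|>\varepsilon$. Evaluating \eqref{eq:claim} at $p$,
\[
\nu_p\big(|\xi_j-\xi_j(p)|>\varepsilon\big)\le2U(p)\le\frac{2\ell^2\e^{2\lambda/\ell}r^{2/\ell}}{\varepsilon^2}+\frac{2W(p)}\lambda .
\]
Now take $\lambda=4n\ell A/\delta$ and $\varepsilon=2\ell\sqrt{n/\delta}\;\e^{\lambda/\ell}r^{1/\ell}$. By \eqref{eq:Wsum}, the probability that $p$ is $\ell$-fast and $|\xi_j(z)-\xi_j(p)|>\varepsilon$ is at most $\delta/(2n)+\delta/(2n)$. The theorem follows by summing over $j$, since $\varepsilon\le\ell\,\e^{5nA/\delta}r^{1/\ell}=Kr^{1/\ell}$.
\end{proof}

\section{Computing the zeros}\label{sec:algo}

By Theorem \ref{thm:loj}, it suffices to follow a random path down to a value of $t$ with polynomially many bits. The Jacobian can be exponentially small along this path, so we use extrapolation of high order to take steps of inverse polynomial length.

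Let $N\ge2$ be an integer, given with the input, that bounds $n$, $d$, $h$, $\kappa$ and the number of terms of $\bff$ and $\bfg$. In the dense case we can take $N=L^{O(1)}$. Our algorithms read only polynomially many bits of the real and complex numbers supplied to them. They are stopped, with failure, if they exceed their time bound.

\subsection{Following a random path}
We use the following standard form of Newton's method.

\begin{lemma}\label{lem:newton}
For $\Lambda\ge1$ there is a computable integer $\Lambda'=(N\Lambda)^{O(1)}$ with the following property. Let $\bfG=\alpha\bff+\beta\bfg$ with $|\alpha|,|\beta|\le\e^\Lambda$, and let $a$ be a zero of $\bfG$ with $\|a\|\le\e^\Lambda$ and $|\det\bfG'(a)|\ge\e^{-\Lambda}$. If $(\alpha_1,\beta_1)$ is within $\e^{-2\Lambda'}$ of $(\alpha,\beta)$, then $\bfG_1=\alpha_1\bff+\beta_1\bfg$ has exactly one zero within $\e^{-\Lambda'}$ of $a$, and this zero is simple and depends continuously on $(\alpha_1,\beta_1)$. From any point within $\e^{-\Lambda'}$ of $a$, it can be computed to $m$ bits in $(N\Lambda m)^{O(1)}$ bit operations.
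\end{lemma}

\begin{proof}
There is a number $E=\exp((N\Lambda)^{O(1)})\ge2$ that bounds the norms of $\bff$, $\bfg$, $\bfG$ and of their first two derivatives on the unit ball around $a$ and, by Cramer's rule, the norm of $\bfG'(a)^{-1}$. Take $\e^{\Lambda'}$ larger than a suitable fixed power of $E$. Inverting the Jacobian at the given point, we obtain a matrix $M$ within $\e^{-\Lambda'/2}$ of $\bfG'(a)^{-1}$. On the ball of radius $\e^{-\Lambda'}$ around $a$, the map $x\mapsto x-M\bfG_1(x)$ has derivative of norm at most $1/2$, and it moves $a$ by at most $\e^{-\Lambda'}/4$. Hence it is a contraction of this ball. We iterate it $O(m)$ times, rounding each iterate to $O(m+\Lambda')$ binary places.
\end{proof}

\begin{proposition}\label{prop:track}
Let $T,k\ge1$ be integers and $0<\delta<1$. Let $a$ be a uniformly random root of $\bfg$ in the torus, and let $\theta\in[0,2\pi)$ be uniform and independent of $a$. Let $z$ be the point over $\e^{-T+\ii\theta}$ obtained by continuing $a$ from $t=\infty$ along the ray of argument $\theta$. Then $z$ is uniform over $|t|=\e^{-T}$. Moreover, there is an algorithm that, given $a$ and $\theta$, performs $(NTk/\delta)^{O(1)}$ bit operations and, with probability at least $1-\delta$, returns $\xi(z)$ and $w(z)$ within $2^{-k}$.
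\end{proposition}

\begin{proof}
For all but finitely many $\theta$, no critical point lies over the ray. We then denote by $z(\sigma)$, $\sigma\in\R$, the continuation of $a$ to $t=\e^{\sigma+\ii\theta}$. For fixed $\theta$ and $\sigma$, the map $a\mapsto z(\sigma)$ is a bijection onto the fiber. Hence $z(\sigma)$ is uniform over $|t|=\e^\sigma$, which proves the first claim. We divide the rest of the proof into four steps.

\emph{Step 1: leaving the start system.} Put $\Lambda_0=4(n+1)A/\delta$. Apply Lemma \ref{lem:basic}(2) at $t_0=\infty$ to the $\xi_j$'s and to $t^n/\det J$. By Markov's inequality, except with probability $\delta/4$ we have $\|a\|\le\e^{\Lambda_0}$ and $|\det\bfg'(a)|\ge\e^{-\Lambda_0}$. Set $T_0=2\Lambda_0'$. Lemma \ref{lem:newton}, applied to $\bfG=\bfg$ and $\bfG_1=t^{-1}\bff+\bfg$, then computes $\xi(z(T_0))$ to any polynomial number of bits.

\emph{Step 2: a strip without critical points.} Let $X^\circ$ be the set of noncritical points over $\C^\times$, on which $t$ is a local isomorphism. Set $\eta=\delta/(8nA)$ and
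\[
\Pi=\{\sigma+\ii\tau\mid-T-1<\sigma<T_0+1,\ |\tau|<\eta\}.
\]
Let $\mathcal E$ be the event that $z(\cdot)$ extends to a holomorphic map $\Pi\to X^\circ$ with $t(z(\zeta))=\e^{\zeta+\ii\theta}$. This is the case if every vertical segment of $\Pi$ starting on the real axis lifts to $X^\circ$.

Otherwise, since $t\colon X\to\PP^1$ is finite, the lift of one of these segments runs into a critical point $b$. Then $\theta$ is within $\eta$ of the argument of $t(b)$. For given $b$ and $\theta$ the segment is determined, and it has at most $e_b$ lifts that end at $b$ and otherwise lie in $X^\circ$. Each of them determines $a$. By Corollary \ref{cor:crit}, the event $\mathcal E$ fails with probability at most
\[
\sum_b\frac\eta\pi\,\frac{e_b}D\le\frac{4nA\eta}\pi\le\frac\delta4 .
\]

\emph{Step 3: bounds on the strip.} Set $T_1=T+T_0+2$, and let $\varphi$ be one of the $n+1$ functions $\xi_j$ and $1/\det J$. For fixed $\theta$ and $\zeta\in\Pi$, distinct roots $a$ for which $\mathcal E$ holds give distinct points $z(\zeta)$, by uniqueness of lifts in $X^\circ$. So the expectation of $1_{\mathcal E}\log^+|\varphi(z(\zeta))|$ is at most $AT_1$, by Lemma \ref{lem:basic}(3). The rectangle $\Pi$ has area $2\eta T_1$. Hence, after discarding a part of $\mathcal E$ of probability at most $\delta/4$, all these functions satisfy
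\[
\int_\Pi\log^+|\varphi(z(\zeta))|\dd\sigma\dd\tau\le\frac{8(n+1)\eta AT_1^2}\delta .
\]
The integrand is subharmonic. We apply the mean value inequality on discs of radius $\eta/2$, and find an explicit $\Lambda=(NT/\delta)^{O(1)}$ such that
\begin{equation}\label{eq:strip}
|t|\le\e^\Lambda,\qquad\|\xi\|\le\e^\Lambda,\qquad|\det J|\ge\e^{-\Lambda}
\end{equation}
at $z(\zeta)$, for every $\zeta$ within $\eta/2$ of the interval $[-T,T_0]$.

\emph{Step 4: continuation.} Write $y(\zeta)=\xi(z(\zeta))$, and suppose that $y(\sigma)$ is known within $\e^{-\Lambda'}$ for some $\sigma\in[-T,T_0]$. Let $q=\lceil\Lambda\rceil+\Lambda'+2$, and consider the nodes $\sigma_i=\sigma+i\gamma$ for $0\le i<q$. Here $\gamma>0$ is a dyadic number, with $\log(1/\gamma)$ polynomially bounded, such that
\[
q\gamma\le\eta/16\qquad\text{and}\qquad|\e^{\sigma_i}-\e^\sigma|\le\e^{-2\Lambda'} .
\]
By \eqref{eq:strip} and Lemma \ref{lem:newton}, we can compute the values $y(\sigma_i)$ to any polynomial number of bits.

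Let $I$ be the polynomial of degree less than $q$ that interpolates these values. For $|\sigma'-\sigma|\le\eta/16$, Hermite's formula gives
\[
y(\sigma')-I(\sigma')=\frac1{2\pi\ii}\int_{|\zeta-\sigma|=\eta/2}\frac{y(\zeta)}{\zeta-\sigma'}\prod_{i}\frac{\sigma'-\sigma_i}{\zeta-\sigma_i}\dd\zeta .
\]
Its norm is at most $(8/7)\,\e^\Lambda(2/7)^q\le\e^{-\Lambda'}/2$. Lagrange's formula amplifies the errors in the data by a factor of at most $q\gamma^{-q}$, whose logarithm is polynomially bounded. Thus we obtain $y(\sigma')$ within $\e^{-\Lambda'}$ in polynomial time, rounded to a number of bits that is the same at every step.

After $O(T_1/\eta)$ such steps we pass from $T_0$ to $-T$. A last use of Lemma \ref{lem:newton}, together with \eqref{eq:w} and \eqref{eq:strip}, gives $\xi(z)$ and $w(z)$ to the required precision.
\end{proof}

\subsection{Recognizing the limit}
We now show that the velocity at $z$ tells whether the path has arrived. This gives our algorithm for sparse systems.

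\begin{theorem}\label{thm:sparse}
There is a randomized algorithm that, given integers $\ell,k\ge1$, $0<\delta<1$ and a uniformly random root of $\bfg$ in the torus, performs $(N\ell k/\delta)^{O(1)}$ bit operations and either fails or returns a point. Its run can be coupled with a point $p$ over $0$, of law $e_p/D$, so that with probability at least $1-\delta$ both of the following hold:
\begin{enumerate}
\item if $p$ is $\ell$-fast, then the algorithm does not fail;
\item if it does not fail, then $\xi(p)$ is finite, it is a zero of $\bff$, and the output is within $2^{-k}$ of it.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\lambda=8n\ell A/\delta$, and let $K$ be the constant in Theorem \ref{thm:loj} for $3\ell$ and $\delta/4$. Choose a polynomially bounded integer $T\ge10\lambda$ such that $K\e^{-T/(3\ell)}\le2^{-k-1}$, and set $r=\e^{-T}$. Run the algorithm of Proposition \ref{prop:track} with error probability $\delta/4$ and precision $2^{-k-2T}$. For the analysis, draw $p$ from its conditional law given $z$ in the joint distribution of \S\ref{sec:harm}.

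Apply Corollary \ref{cor:markov} to the $2n$ functions $w_j^\ell/t$ and $t/w_j^{3\ell}$. Except with probability $4n\ell A/\lambda=\delta/2$, each of them that is finite at $p$ has modulus at most $\e^\lambda$ at $z$. Assume this is so. If $p$ is $\ell$-fast, then
\begin{equation}\label{eq:small}
\|w(z)\|\le\e^{(\lambda-T)/\ell}\le\e^{-0.9\,T/\ell}.
\end{equation}
If $p$ is not $3\ell$-fast, then some $t/w_j^{3\ell}$ vanishes at $p$ by Lemma \ref{lem:fast}(1), and so
\begin{equation}\label{eq:large}
\|w(z)\|\ge\e^{-(\lambda+T)/(3\ell)}\ge\e^{-0.4\,T/\ell}.
\end{equation}

Since $T\ge10\ell$, we can compare the computed velocity with a rational threshold so as to accept whenever \eqref{eq:small} holds and reject whenever \eqref{eq:large} holds. The algorithm returns its approximation of $\xi(z)$ if it accepts, and fails otherwise. This proves (1). If it accepts, then $p$ is $3\ell$-fast. By Theorem \ref{thm:loj}, outside a further event of probability $\delta/4$ we then have $\|\xi(z)-\xi(p)\|\le2^{-k-1}$, which proves (2).
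\end{proof}

\begin{proposition}\label{prop:test}
In the setting of Theorem \ref{thm:sparse}, let $P_1,\dots,P_q\in\Z[x_1,\dots,x_n]$ have degree at most $s$ and satisfy $\|P_i\|_1\le\e^{sh}$. Suppose that they can be evaluated at a point of $\Q(\ii)^n$ in time polynomial in $N$, $s$ and the bit size of the point. Then, in $(N\ell ksq/\delta)^{O(1)}$ bit operations and with total error probability at most $\delta$, the algorithm can also decide which $P_i$'s vanish at $\xi(p)$, whenever it does not fail.
\end{proposition}

\begin{proof}
Put $\lambda=2(n+qs)H/\delta$, and apply Corollary \ref{cor:markov} to the $\xi_j$'s and to the functions $1/P_i(\xi)$. Except with probability $\delta/2$, if $\xi(p)$ is finite then $\|\xi(p)\|\le\e^\lambda$, and each $P_i(\xi(p))$ is either zero or of modulus at least $\e^{-\lambda}$. Within distance $2^{-k}$ of such a point, $P_i$ varies by at most $2^{-k}s\,\e^{sh}(\e^\lambda+1)^s$. We increase $k$ by a polynomial amount to make this smaller than $\e^{-\lambda}/3$, run the algorithm with error probability $\delta/2$, and evaluate the $P_i$'s at its output.
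\end{proof}

We can now derive the algorithmic results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:smale}]
In the dense case, a uniformly random root of $\bfg$ is a vector of independent roots of unity. Theorem \ref{thm:main} then follows from Theorem \ref{thm:sparse} and Lemma \ref{lem:fast}(2).

For the corollary, take successively $\ell'=1,2,4,\dots$. For each value, run the algorithm of Theorem \ref{thm:main} with exponent $\ell'$ and $\delta=1/(80(n+1)^2\ell')$, doing so $5(n+1)$ times in each of the $n+1$ standard charts. Return the first point obtained. The probability of ever returning a wrong point is at most $\sum_{\ell'}1/(16\ell')=1/8$.

By B\'ezout's theorem, some chart contains zeros of total multiplicity at least $D/(n+1)$. For the first $\ell'\ge\ell$, each run in that chart returns a point with probability at least $1/(2n+2)$. So all these runs fail with probability at most $\e^{-5/2}<1/8$.
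\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We work in the dense case. Set $m=\lceil4/\varepsilon\rceil$ and, for $a\in V(\bff)$ and $j\ge0$, put
\[
\mu_j(a)=\dim_\C\C[y]/\big((\bff(a+y))+(y_1,\dots,y_n)^{j+1}\big).
\]
We have $\mu_0(a)=1$. By Nakayama's lemma, this sequence increases strictly until it reaches $m_a$ if $a$ is isolated, and increases strictly forever otherwise. Hence $\mu_m(a)\le m$ if and only if $a$ is isolated with $m_a\le m$, and in that case $\mu_m(a)=m_a$.

Let $M(x)$ be the matrix whose columns are the coefficient vectors of the polynomials $y^\alpha f_i(x+y)$, $|\alpha|\le m$, truncated after degree $m$ in $y$. It has $B=\binom{n+m}m\le(n+1)^m$ rows and $nB$ columns, and $\mu_m(a)=B-\rank M(a)$. For $i=1,\dots,B$, draw matrices $S_i$ and $S_i'$ of formats $i\times B$ and $nB\times i$, with independent uniform entries in $\{1,\dots,\lceil2B^2/\delta\rceil\}$, and set $P_i=\det(S_iM(x)S_i')$. For a fixed $a$, the Schwartz--Zippel lemma shows that, except with probability $\delta$, we have $P_i(a)\ne0$ exactly when $i\le\rank M(a)$. The $P_i$'s satisfy the hypotheses of Proposition \ref{prop:test} with $s=(LB/\delta)^{O(1)}$, and they are independent of $p$.

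Let $\chi(p)=1/m_{\xi(p)}$ if $\xi(p)$ is an isolated zero of multiplicity at most $m$, and $\chi(p)=0$ otherwise. In the first case $p$ is $m$-fast. So Proposition \ref{prop:test}, applied with $\ell=m$, computes $\chi(p)$ except with probability $2\delta$, if we return $0$ in case of failure.

By Lemma \ref{lem:fast}(2), the expectation of $D\chi(p)$ is the number of isolated zeros of multiplicity at most $m$, and there are at most $D/m\le\varepsilon D/4$ other isolated zeros. We average $O(\varepsilon^{-2})$ independent runs, with $\delta$ a small multiple of $\varepsilon^2$, and conclude by Chebyshev's inequality.
\end{proof}

\section{Relation to earlier work and further examples}\label{sec:comp}

Effective \L ojasiewicz inequalities that hold at all points were proved by Brownawell \cite{Bro88} and by Ji, Koll\'ar and Shiffman \cite{JKS92}. In an arithmetic inequality of that kind, the logarithm of the constant has to be exponential in $n$, even at a simple zero. The following variant of a familiar example shows this. It also shows that the exceptional set in Theorem \ref{thm:loj} cannot be removed.

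\begin{example}
For $n\ge3$, consider the dense case with
\[
f_1=2x_1-1,\qquad f_i=x_i-x_{i-1}^2\ \ (1<i<n),\qquad f_n=x_{n-1}x_n .
\]
The only zero in $\C^n$ is simple, with $x_{n-1}=2^{-2^{n-2}}$ and $x_n=0$. Along the path that converges to it,
\[
\xi_n=\frac{t\,(1-\xi_n^2)}{\xi_{n-1}}\sim2^{2^{n-2}}\,t\qquad\text{as }t\to0 .
\]
\end{example}

It is well known that products over all the roots obey better bounds than individual roots do. This is the principle behind the aggregate separation bounds of Emiris, Mourrain and Tsigaridas \cite{EMT20}, and Lemma \ref{lem:basic}(2) is an estimate of that type. The function $W$ is the Poisson--Jensen majorant of Nevanlinna theory \cite{Nev70}, and the quantity bounded in Proposition \ref{prop:eq} is essentially a height over $\Q(t)$ in the sense of Moriwaki \cite{Mor00}. Proposition \ref{prop:major} combines these ingredients to control a whole disc of parameters. By contrast, the endgames in \cite{MSW91,HV98} operate in a punctured disc where the path under study meets no branch point.

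The deformation of a degenerate system to one with known roots underlies Canny's generalized characteristic polynomial \cite{Can90}. A random argument for $t$ is the usual ``gamma trick'' \cite{SW05}. Following a uniformly random root, so that its cost is an average over all paths, is an idea of Beltr\'an and Pardo \cite{BP11}. The polynomial bounds in \cite{BP11,BC11,Lai17} concern random or randomly perturbed systems, or depend on a condition number of the input. The bit complexity bound in \cite{BL13} and the bounds for sparse systems in \cite{Mal23} also depend on condition numbers. None of these covers a singular target. Lecerf's Newton operator \cite{Lec02} does treat multiple zeros, at a cost polynomial in the multiplicity. As for Theorem \ref{thm:count}, the exact number of solutions of a zero-dimensional system can be computed within the counting hierarchy \cite{AGS26}.

Our results have limits. Some possibility of failure must be allowed in Theorem \ref{thm:main}, since deciding whether a square system has a zero in $\C^n$ is NP-hard. For general supports, Theorem \ref{thm:sparse} requires a random root of a start system, which we supply only in the dense case. Finally, we do not obtain polynomial time when almost all the paths converge with exponentially small exponents. No method that is insensitive to small changes of the coefficients can do so, as the last example shows.

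\begin{example}
Let $f_1=x_1^2$ and $f_i=x_i^2-x_{i-1}$ for $i=2,\dots,n$. The only zero is the origin, and its \L ojasiewicz exponent is $2^n$. After adding $2^{-b}$ to $f_1$, all the zeros satisfy $|x_n|=2^{-b/2^n}$. Hence about $2^nk$ bits of the coefficients are needed to determine a zero to $k$ bits.
\end{example}

We do not know whether the dependence on $\ell$ in Corollary \ref{cor:smale} can be removed by an algorithm that uses the coefficients exactly.

\begin{thebibliography}{MSW91}

\bibitem[AS60]{AS60} L. V. Ahlfors and L. Sario, \emph{Riemann surfaces}, Princeton Univ. Press, 1960.

\bibitem[AGS26]{AGS26} R. Andrews, A. Garg, and \'E. Schost, \emph{Hilbert's Nullstellensatz is in the counting hierarchy}, arXiv:2602.17904, 2026.

\bibitem[BL13]{BL13} C. Beltr\'an and A. Leykin, \emph{Robust certified numerical homotopy tracking}, Found. Comput. Math. \textbf{13} (2013).

\bibitem[BP11]{BP11} C. Beltr\'an and L. M. Pardo, \emph{Fast linear homotopy to find approximate zeros of polynomial systems}, Found. Comput. Math. \textbf{11} (2011).

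\bibitem[Bro88]{Bro88} W. D. Brownawell, \emph{Local Diophantine Nullstellen inequalities}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[BC11]{BC11} P. B\"urgisser and F. Cucker, \emph{On a problem posed by Steve Smale}, Ann. of Math. (2) \textbf{174} (2011).

\bibitem[Can90]{Can90} J. Canny, \emph{Generalised characteristic polynomials}, J. Symbolic Comput. \textbf{9} (1990).

\bibitem[DS15]{DS15} C. D'Andrea and M. Sombra, \emph{A Poisson formula for the sparse resultant}, Proc. Lond. Math. Soc. (3) \textbf{110} (2015).

\bibitem[EMT20]{EMT20} I. Z. Emiris, B. Mourrain, and E. Tsigaridas, \emph{Separation bounds for polynomial systems}, J. Symbolic Comput. \textbf{101} (2020).

\bibitem[GLS01]{GLS01} M. Giusti, G. Lecerf, and B. Salvy, \emph{A Gr\"obner free alternative for polynomial system solving}, J. Complexity \textbf{17} (2001).

\bibitem[HS95]{HS95} B. Huber and B. Sturmfels, \emph{A polyhedral method for solving sparse polynomial systems}, Math. Comp. \textbf{64} (1995).

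\bibitem[HV98]{HV98} B. Huber and J. Verschelde, \emph{Polyhedral end games for polynomial continuation}, Numer. Algorithms \textbf{18} (1998).

\bibitem[JKS92]{JKS92} S. Ji, J. Koll\'ar, and B. Shiffman, \emph{A global \L ojasiewicz inequality for algebraic varieties}, Trans. Amer. Math. Soc. \textbf{329} (1992).

\bibitem[Lai17]{Lai17} P. Lairez, \emph{A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time}, Found. Comput. Math. \textbf{17} (2017).

\bibitem[Lec02]{Lec02} G. Lecerf, \emph{Quadratic Newton iteration for systems with multiplicity}, Found. Comput. Math. \textbf{2} (2002).

\bibitem[Mal23]{Mal23} G. Malajovich, \emph{Complexity of sparse polynomial solving 2: renormalization}, IMA J. Numer. Anal. \textbf{43} (2023).

\bibitem[MSW91]{MSW91} A. P. Morgan, A. J. Sommese, and C. W. Wampler, \emph{Computing singular solutions to nonlinear analytic systems}, Numer. Math. \textbf{58} (1991).

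\bibitem[Mor00]{Mor00} A. Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. \textbf{140} (2000).

\bibitem[Nev70]{Nev70} R. Nevanlinna, \emph{Analytic functions}, Springer, 1970.

\bibitem[Ren89]{Ren89} J. Renegar, \emph{On the worst-case arithmetic complexity of approximating zeros of systems of polynomials}, SIAM J. Comput. \textbf{18} (1989).

\bibitem[SS75]{SS75} G. Scheja and U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. \textbf{278/279} (1975).

\bibitem[SS93]{SS93} M. Shub and S. Smale, \emph{Complexity of B\'ezout's theorem. I. Geometric aspects}, J. Amer. Math. Soc. \textbf{6} (1993).

\bibitem[Sma98]{Sma98} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998).

\bibitem[SW05]{SW05} A. J. Sommese and C. W. Wampler, \emph{The numerical solution of systems of polynomials arising in engineering and science}, World Scientific, 2005.

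\end{thebibliography}

\end{document}
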